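\documentclass[a4paper,leqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bH}{{\mathbb H}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
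\newcommand{\cR}{{\mathcal R}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\la}{\longrightarrow}
\newcommand{\debar}{{\overline{\partial}}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ext}{{\textstyle\bigwedge}}

\begin{document}

\title[Coleman--Oort and Prym loci of large degree]{Twisted period maps, the Coleman--Oort
problem and Prym loci of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix $g\geq 2$ and consider the Prym varieties of \'etale abelian covers of degree $d$ of curves of
genus $g$. We prove the analogue of the Coleman--Oort conjecture for their locus when $d$ is large
with respect to $g$. In fact it is shown that, for any $D$ and all large $d$, this locus meets each
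totally geodesic subvariety of dimension at most $D$ in a finite set. In particular, it has only
finitely many CM points. For $g\geq 3$ and large prime degree we also locate the positive
dimensional Hodge locus. It lies over a proper closed subset of $\cM_g$ that does not depend on the
degree, and every family of covers not lying over this subset has the largest possible monodromy
group. The main tool is a limit in which the period map of a flat line bundle becomes a linear flow
on a generalised Jacobian.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

For $g,d\geq 2$, let $\cR_{g,d}$ be the moduli space of pairs $(C,G)$, where $C$ is a smooth complex
projective curve of genus $g$ and $G\subset \Pic^0(C)$ is a subgroup of order $d$. Such a pair is the
same as a connected \'etale abelian cover $\widetilde C\la C$ of degree $d$. Its Prym variety $P(C,G)$
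is the identity component of the kernel of the norm map. It has dimension $(d-1)(g-1)$ and inherits a
polarization from the Jacobian of $\widetilde C$. So there is a Prym map
$$
\cP\ :\ \cR_{g,d}\ \la\ \cA
$$
to the moduli space of polarized abelian varieties of this dimension. The type of the polarization
depends on the component of $\cR_{g,d}$. The image of $\cP$ is the \emph{Prym locus}.

An algebraic subvariety of $\cA$ is \emph{totally geodesic} if it is the image of a totally geodesic
complex submanifold of the Siegel space. Special (or Shimura) subvarieties are totally geodesic. We say
that a subvariety is \emph{generically contained} in a locus if a dense open subset of it lies in that
locus. The Coleman--Oort conjecture predicts that, in large genus, no special subvariety of positive
dimension is generically contained in the locus of Jacobians \cite{mo}. Colombo, Frediani, Ghigi and
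Penegini \cite{cfgp} raised the corresponding question for Prym varieties of double covers. It is one
of the reasons for studying the second fundamental form of the Prym map \cite{cf1}, \cite{cf2}, which
Biswas, Colombo, Frediani and Ghigi have recently expressed through a twisted bidifferential
\cite{bcfg}.

Our first result answers this question for abelian covers of large degree. It excludes not only
containment, but all intersections of positive dimension.

\begin{theorem}[{Theorem \ref{geodesic}}]\label{thmi1}
For all $g\geq 2$ and $D\geq 0$ there is an integer $d_0(g,D)$ with the following property. If
$d\geq d_0(g,D)$ and $Y\subset\cA$ is a totally geodesic subvariety of dimension at most $D$, then
$\cP^{-1}(Y)\subset \cR_{g,d}$ is a finite set.
\end{theorem}

\begin{corollary}[{Corollary \ref{co}}]\label{cori}
If $d\geq d_0(g,3g-3)$, then no totally geodesic subvariety of positive dimension is generically
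contained in the Prym locus, and $P(C,G)$ has complex multiplication for only finitely many points of
$\cR_{g,d}$.
\end{corollary}

A lower bound on $d$ is needed. For $g=2$ and $d=7$ the Prym locus is dense in a special subvariety of
dimension three \cite{lo}. Our bound depends on $g$ and is not computed, so the question of
\cite{cfgp}, in which $d=2$ and $g$ grows, is not settled here.

Earlier work on Prym loci gives upper bounds, linear in the genus, for the dimension of totally
geodesic submanifolds \cite{cf2}. It also decides whether certain full families of Galois covers are
special \cite{cfgp}, \cite{fr}, \cite{gm}, \cite{moh}. For Jacobians, a proof of the Coleman--Oort
conjecture in genus at least $1000$ is given in a recent preprint of J.~Chen \cite{chen}. That result
does not imply Corollary \ref{cori}, even for special subvarieties, because a condition on $P(C,G)$
says nothing about the factor $\Pic^0(C)$ of the Jacobian of $\widetilde C$. It is not used here.

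Our second result concerns special subvarieties of every dimension. Let $d=\ell$ be an odd prime. Then
$H^1(P(C,G),\bC)$ is the sum of $\ell-1$ eigenspaces of dimension $2g-2$, which are dual in pairs.
Hence the connected algebraic monodromy group of any algebraic family of covers is contained in
\begin{equation}\label{max}
\SL(2g-2,\bC)^{(\ell-1)/2}.
\end{equation}
Each eigenspace has Hodge numbers $(g-1,g-1)$, so the complexified Hodge group of $P(C,G)$ is contained
in \eqref{max} as well.

\begin{theorem}[{Theorem \ref{monodromy} and Corollary \ref{hodge}}]\label{thmi2}
For every $g\geq 3$ there are an integer $N$ and a proper Zariski closed subset $\cE_g\subset\cM_g$
such that the following statements hold for all primes $\ell>N$.
\begin{enumerate}
\item Along every irreducible algebraic curve in $\cR_{g,\ell}$ that does not lie over $\cE_g$, the
connected monodromy group of the Prym varieties is the whole group \eqref{max}.
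\item For all but countably many pairs $(C,G)$ with $[C]\notin\cE_g$, the complexified Hodge group of
$P(C,G)$ is \eqref{max}. In particular, $P(C,G)$ is then simple, with endomorphism algebra
$\bQ(\zeta_\ell)$.
\end{enumerate}
The set $\cE_g$ consists of the curves that have a nontrivial automorphism, and of those whose Jacobian
has a nonzero proper abelian subvariety of degree at most $N$.
\end{theorem}

An exceptional set cannot be avoided. The monodromy is smaller for covers of hyperelliptic curves, and
for covers pulled back from a curve of genus between $2$ and $g-1$.

The monodromy over the whole moduli space was determined by Looijenga \cite{looijenga}; see \cite{lls}
for nonabelian covers. Lawrence and Sawin \cite{ls}, and Javanpeykar, Kr\"amer, Lehn and Maculan
\cite{jklm}, prove big monodromy for most torsion twists of a given family of subvarieties of a fixed
abelian variety. There the family is chosen first, and the exceptional twists depend on it. In Theorem
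\ref{thmi2} a single bound serves for all families, and this is what allows one to control the Hodge
locus of a given $\cR_{g,\ell}$. For a fixed variation of Hodge structure, the atypical Hodge locus of
positive dimension is governed by the finiteness theorem of Baldi, Klingler and Ullmo \cite{bku}, which
has effective versions \cite{bd}, \cite{bu}. Theorem \ref{thmi2} says where this locus lies, uniformly
in $\ell$.

Both theorems are proved by letting the twist vary. A flat line bundle $\chi=(L,\nabla)$ on $C$ and a
deformation $\{C_t\}$ of $C$ give a period map $F_\chi(t)$ with values in a Grassmannian. The
properties to be excluded impose algebraic conditions on a jet of $F_\chi$. If these hold on a large
finite group of characters, then they hold on the universal vector extension of a nonzero abelian
subvariety of $\Pic^0(C)$. One can then move the connection to infinity in the direction of a
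holomorphic $1$-form $\omega$, where the period map becomes explicit.

\begin{theorem}[{Theorem \ref{limit}}]\label{thmi3}
Assume that $L$ is nontrivial and $\omega\neq0$. Let $Z$ be the divisor of $\omega$ and let $\xi$ be
the Kodaira--Spencer class. As $\hbar\to0$, the rescaled period map
$u\longmapsto F_{(L,\nabla+\omega/\hbar)}(\hbar u)$ converges, in suitable bases, to
$$
u\ \longmapsto\ H^0(C,K_C\otimes L_u)\ \subset\ H^0(Z,K_C\otimes L\vert_Z),
$$
where $L_u$ moves linearly on the generalised Jacobian of $(C,Z)$ with velocity $\xi\omega$.
\end{theorem}

Some of the ideas come from other settings. The limit is constructed with Deligne's
$\lambda$-connections \cite{simpson}, and the corresponding limit of the isomonodromy flow is computed
in \cite{tchen}. The replacement of a finite group by an algebraic group of bounded degree is a
commutative instance of the method of Larsen and Pink \cite{lp}. Algebraic conditions on period maps
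are used to study Hodge loci in \cite{bd} and \cite{bu}. The use of a torus indexed by the zeros of a
general $1$-form parallels Kr\"amer's use of the Gauss map for Tannaka groups \cite{kramer}.

The paper is organised in the following way. Section \ref{se2} fixes the notation for flat line
bundles, period maps and generalised Jacobians. The limit is constructed in Section \ref{se3}. Section
\ref{se4} passes from finite groups to abelian varieties. Theorem \ref{thmi1} and its corollaries are
proved in Section \ref{se5}, and Theorem \ref{thmi2} is proved in Section \ref{se6}.

\section{Preliminaries}\label{se2}

Throughout, $C$ has genus $g\geq2$ and $n:=g-1$. We write $J:=\Pic^0(C)$, with multiplicative notation,
and $\Theta$ for its principal polarization. The degree of an abelian subvariety $A\subset J$ is
$\Theta^{\dim A}\cdot A$.

\subsection{Flat line bundles}

Let $J^\natural$ be the group of pairs $\chi=(L,\nabla)$, where $L\in J$ and $\nabla$ is a holomorphic
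connection on $L$. It is an algebraic group, and it is an extension of $J$ by the vector space
$H^0(C,K_C)$ \cite{mm}. As a complex Lie group,
$$
J^\natural\ =\ H^1(C,\bC)/H^1(C,2\pi i\bZ)\ =\ \operatorname{Hom}(\pi_1(C),\bC^*).
$$
Each torsion point of $J$ has exactly one torsion lift to $J^\natural$. In this way finite subgroups of
$J^m$ will be regarded as subgroups of $(J^\natural)^m$.

An abelian subvariety $A\subset J^m$ corresponds to a Hodge substructure
$\Lambda\subset H^1(C,\bQ)^m$, with $\Lie A=\Lambda^{0,1}$. Set
$$
V_A\ :=\ \Lambda^{1,0}\ \subset\ H^0(C,K_C)^m,
$$
and let $A^\natural\subset(J^\natural)^m$ be the image of $\Lambda_\bC$. The group $A^\natural$ maps
onto $A$ and contains $V_A$.

\begin{lemma}\label{natural}
A connected algebraic subgroup $Q\subset (J^\natural)^m$ with image $A\subset J^m$ contains
$A^\natural$.
\end{lemma}

\begin{proof}
The kernel of $Q\la A$ is a vector space, so every torsion point of $A$ has a torsion lift in $Q$.
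Therefore $Q$ contains the image of $2\pi i\Lambda$. As $Q$ is a closed complex subgroup, its Lie
algebra contains $2\pi i\Lambda_{\mathbb R}$, and hence $\Lambda_\bC$.
\end{proof}

\subsection{Twisted period maps}\label{se2.2}

Let $\{C_t\}$ be a holomorphic family of curves over a disc, with $C_0=C$ and Kodaira--Spencer class
$\xi\in H^1(C,T_C)$. The local systems on the fibers, and their cohomology groups, are identified by a
$C^\infty$ trivialization. For $\chi=(L,\nabla)$ with $L$ nontrivial, let $H_\chi$ be the first
cohomology group of the local system of horizontal sections. It has dimension $2n$. For $t$ near $0$,
the classes of the twisted holomorphic $1$-forms on $C_t$ form a subspace of dimension $n$. This gives
the \emph{twisted period map}
$$
t\ \longmapsto\ F_\chi(t)\ \in\ \Gr(n,H_\chi).
$$
If $G\subset J$ is finite and $P_t$ is the Prym variety of the corresponding cover of $C_t$, then the
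decomposition into eigenspaces for the deck group is
\begin{equation}\label{eigen}
H^1(P_t,\bC)\ =\ \bigoplus_{\chi\in G\setminus\{1\}}H_\chi,\qquad
H^{1,0}(P_t)\ =\ \bigoplus_{\chi\in G\setminus\{1\}}F_\chi(t).
\end{equation}
A \emph{Pl\"ucker vector} of a holomorphic map $F$ from a disc to $\Gr(n,H)$ is a holomorphic map
$\sigma$ to $\ext^nH$ such that $\sigma(t)$ spans $\ext^nF(t)$ for every $t$.

Fix a finite subset of $C$. The space $H^1(C,T_C)$ has a basis represented by Beltrami differentials
that vanish near this subset, and the small linear combinations of these form a Kuranishi family of $C$.
So for small $t$ we may regard $C_t$ as the surface $C$ with the complex structure whose $(1,0)$-forms
are
\begin{equation}\label{beltrami}
\beta+\mu_t\beta,\qquad \beta\ \text{ of type $(1,0)$ on } C.
\end{equation}
Here $\mu_t=t\mu+O(t^2)$ is a combination of the chosen Beltrami differentials with coefficients
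holomorphic in $t$, and $\mu$ represents $\xi$.

\subsection{Admissible families}

\begin{definition}\label{admissible}
The family $\{C_t\}$ is \emph{admissible} if the following four conditions hold.
\begin{enumerate}
\item[(a)] The class $\xi$ is nonzero.
\item[(b)] For each $m$, every Hodge substructure of $H^1(C,\bQ)^m$ remains a Hodge substructure for
all $t$.
\item[(c)] For each nonzero abelian subvariety $A\subset J$, let $V_A(t)\subset H^0(C_t,K_{C_t})$ be
the deformation of $V_A$ given by (b). For small $t$ its base divisor is $\sum_i m_ip_i(t)$, where the
$m_i$ are constant and the $p_i$ are disjoint holomorphic sections.
\item[(d)] Every automorphism of $C$ fixes $\xi$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{general}
A nonconstant family over a disc becomes admissible when the origin is moved to any point outside a
countable set.
\end{lemma}

\begin{proof}
Condition (a) fails on a discrete set. The locus where a given rational subspace is a Hodge
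substructure is analytic, and so is the locus fixed by a given mapping class. Each of these countably
many loci is either discrete or the whole disc. Removing the discrete ones gives (b) and (d). For each
of the countably many Hodge substructures that persist, and each $j\geq 1$, the base points of
multiplicity at least $j$ form an analytic set that is finite over the disc. Off a discrete set it is a
covering space, which gives (c).
\end{proof}

Differentiating condition (b) gives, for every abelian subvariety $A\subset J^m$,
\begin{equation}\label{tangent}
\xi\cup V_A\ \subset\ \Lie A .
\end{equation}

\subsection{Generalised Jacobians}\label{se2.4}

Take a nonzero $\omega\in H^0(C,K_C)$ and let $Z$ be its divisor, which may be nonreduced. The
generalised Jacobian $J_Z$ is the group of isomorphism classes of pairs $x=(M,s)$, where $M\in J$ and
$s$ is a trivializing section of $M\vert_Z$ \cite[Ch.~V]{serre}. We write $\overline x:=M$. The
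algebraic group $J_Z$ is an extension of $J$ by $H^0(\cO_Z^*)/\bC^*$. Its Lie algebra is
$H^1(C,\cO_C(-Z))$. The sign is fixed by requiring that, for a $(0,1)$-form $\gamma$ vanishing near
$Z$, the element $\exp[\gamma]$ be the trivial $C^\infty$ line bundle with the Dolbeault operator
$\debar-\gamma$ and the section $1$. Contraction with $\omega$ is an isomorphism from $T_C$ to
$\cO_C(-Z)$. So $\xi$ gives an element
$$
\xi\omega\ \in\ \Lie J_Z,
$$
which is nonzero if $\xi$ is nonzero. Its image in $\Lie J$ is $\xi\cup\omega$.

Normalise the Poincar\'e bundle at a point $p$ of $Z$. The spaces
$$
\cH_L\ :=\ H^0(Z,K_C\otimes L\vert_Z)
$$
then form a vector bundle $\cH$ of rank $2n$ on $J$. The group $J_Z$ acts algebraically on $\cH$,
covering the translations of $J$. Namely, $(M,s)$ acts as multiplication by $s$, the fiber $M_p$ being
trivialized by $s(p)$. If $L$ is nontrivial, then $H^0(C,L)=0$, and so
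$$
\cF_L\ :=\ H^0(C,K_C\otimes L)
$$
is a subspace of $\cH_L$ of dimension $n$. These subspaces form a subbundle $\cF$ of $\cH$ over
$J\setminus\{\cO_C\}$. For nontrivial $L$ define
\begin{equation}\label{Phi}
\Psi_L(x)\ :=\ x^{-1}\cF_{L\otimes\overline x}\ \in\ \Gr(n,\cH_L),\qquad
\Phi_{L,\omega}(u)\ :=\ \Psi_L(\exp(u\,\xi\omega)).
\end{equation}
The map $\Psi_L$ is a morphism on the Zariski open subset of $J_Z$ where $L\otimes\overline x$ is
nontrivial. For small $u_0$ and $x=\exp(u_0\,\xi\omega)$ we have
\begin{equation}\label{shift}
\Phi_{L\otimes\overline x,\,\omega}(u)\ =\ x\,\Phi_{L,\omega}(u_0+u).
\end{equation}

\section{Construction of a limit of twisted period maps}\label{se3}

\begin{theorem}\label{limit}
Let $\{C_t\}$ be a family over a disc. Take $(L,\nabla)\in J^\natural$ with $L$ nontrivial, and a
nonzero $\omega\in H^0(C,K_C)$. For $\hbar\neq0$ set $\chi_\hbar:=(L,\nabla+\omega/\hbar)$. There are
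linear isomorphisms $j_\hbar:H_{\chi_\hbar}\la\cH_L$ such that the map
$$
(\hbar,u)\ \longmapsto\ j_\hbar\bigl(F_{\chi_\hbar}(\hbar u)\bigr)\ \in\ \Gr(n,\cH_L)
$$
extends holomorphically to a neighbourhood of $(0,0)$, with the value $\Phi_{L,\omega}(u)$ at $(0,u)$.
\end{theorem}

\begin{proof}
Regard $\nabla$ as an operator of type $(1,0)$ on $C^\infty$ forms with values in $L$. For every
$\hbar\in\bC$ set
$$
\nabla_\hbar\ :=\ \hbar\nabla+\omega\wedge{},\qquad D_\hbar\ :=\ \nabla_\hbar+\debar .
$$
Then $D_\hbar^2=0$. Let $\bH_\hbar$ be the first cohomology group of $D_\hbar$. A $1$-form will be
written as the pair $(\beta,\gamma)$ of its parts of types $(1,0)$ and $(0,1)$. It is $D_\hbar$-closed
if and only if $\debar\beta+\nabla_\hbar\gamma=0$.

We first identify all the spaces $\bH_\hbar$ with one another. Choose Hermitian metrics, and let
$\mathsf h$ be the harmonic projection for $\debar$. As $H^0(C,L)=0$, there is a unique $f$ with
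$\gamma=\mathsf h(\gamma)+\debar f$. Define
\begin{equation}\label{kappa}
\kappa_\hbar(\beta,\gamma)\ :=\ \bigl(\mathsf h(\beta-\nabla_\hbar f),\,\mathsf h(\gamma)\bigr)\ \in\
H^0(C,K_C\otimes L)\oplus H^1(C,L).
\end{equation}
This map vanishes on $D_\hbar$-exact forms. If it vanishes on a closed form $(\beta,\gamma)$, then
$(\beta,\gamma)-D_\hbar f$ is a holomorphic $1$-form with zero harmonic part, so it is zero. The
restriction of $\kappa_\hbar$ to closed forms is surjective, because $H^1(C,K_C\otimes L)=0$. Hence
$\kappa_\hbar$ induces an isomorphism from $\bH_\hbar$ to the right-hand side of \eqref{kappa}.

For $\hbar\neq0$, the maps $f\longmapsto\hbar f$ on sections, $(\beta,\gamma)\longmapsto
\beta+\hbar\gamma$ on $1$-forms and the identity on $2$-forms transform $D_\hbar$ into the de Rham
differential of $\chi_\hbar$. So $\bH_\hbar\cong H_{\chi_\hbar}$. For $\hbar=0$ we have the Dolbeault
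resolution of the complex $\omega:L\la K_C\otimes L$, whose only cohomology sheaf is
$K_C\otimes L\vert_Z$. So $\bH_0\cong\cH_L$. If $(\beta,\gamma)$ is $D_0$-closed and $\gamma$ vanishes
near $Z$, this isomorphism sends its class to $\beta\vert_Z$. Let $j_\hbar$ be the composition
$$
H_{\chi_\hbar}\ \cong\ \bH_\hbar\ \xrightarrow{\ \kappa_0^{-1}\kappa_\hbar\ }\ \bH_0\ \cong\ \cH_L .
$$

Now choose $\mu_t$ as in \eqref{beltrami}, vanishing near $Z$, and set
$\nu(\hbar,u):=\mu_{\hbar u}/\hbar$. This is holomorphic in $(\hbar,u)$, and $\nu(0,u)=u\mu$. The
twisted holomorphic $1$-forms on $C_{\hbar u}$ are the closed forms $\beta+\mu_{\hbar u}\beta$.
Therefore, inside $\bH_\hbar$, the subspace $F_{\chi_\hbar}(\hbar u)$ consists of the classes of the
pairs $(\beta,\nu\beta)$ such that
\begin{equation}\label{pde}
\debar\beta+\nabla_\hbar\bigl(\nu(\hbar,u)\beta\bigr)\ =\ 0 .
\end{equation}
The left-hand side defines a holomorphic family of bounded operators between Sobolev spaces. At $(0,0)$
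the operator is $\debar$, which is surjective with kernel $H^0(C,K_C\otimes L)$. So near $(0,0)$ the
solutions of \eqref{pde} form a holomorphic vector bundle of rank $n$. They are smooth, since the
equation is elliptic there. The map $\beta\longmapsto\kappa_\hbar(\beta,\nu\beta)$ on this bundle is
holomorphic, and it is injective at $(0,0)$. This gives the holomorphic extension.

At $\hbar=0$ equation \eqref{pde} reads
$$
\debar\beta-u\,(\mu\omega)\wedge\beta\ =\ 0 .
$$
Its solutions are the holomorphic sections of $K_C\otimes L\otimes\overline x$, where
$x=\exp(u\,\xi\omega)$. As $u\mu\beta$ vanishes near $Z$, their classes in $\cH_L$ are their
restrictions to $Z$. These form the subspace $\Phi_{L,\omega}(u)$.
\end{proof}

\section{An abelian variety from a finite group of characters}\label{se4}

Let $\cJ_k$ be the variety of $k$-jets at $0$ of maps from a disc to $\Gr(n,\bC^{2n})$. Fix $m\geq 1$,
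an algebraic variety $S$ of parameters, and a Zariski closed subset
$$
\cY\ \subset\ S\times\cJ_k^{\,m}
$$
that is preserved by $\GL(2n,\bC)^m$. By this invariance it makes sense to say that $m$ germs of maps
to Grassmannians of arbitrary $2n$-dimensional spaces \emph{satisfy} $\cY_s$, for $s\in S$. Given a
family $\{C_t\}$ and $s\in S$, let
$$
\Sigma\ \subset\ (J^\natural)^m
$$
be the set of all $(\chi_1,\dots,\chi_m)$ such that either one of the underlying line bundles is
trivial, or $(F_{\chi_1},\dots,F_{\chi_m})$ satisfies $\cY_s$.

\begin{lemma}\label{algebraic}
There are an affine scheme $B$ of finite type, a smooth projective curve $\cC_0\la B$ of genus $g$, and
a Zariski closed subset $\Sigma_B$ of the $m$-th fiber power $X$ of $J^\natural(\cC_0/B)$, such that
every pair $(C,\Sigma)$ as above is isomorphic to a fiber of $(\cC_0,\Sigma_B)$.
\end{lemma}

\begin{proof}
Set $R:=\bC[t]/(t^{k+1})$. Let $B$ be the product of $S$ with the scheme of $k$-jets of a fine moduli
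space of pointed curves with level structure. There is a universal curve $\cC$ over
$B\times\operatorname{Spec}R$, and the $k$-jet of every family occurs in it. Let $\cC_0$ be its
reduction modulo $t$. Replace $B$ by the disjoint union of the members of a finite affine open cover,
so that $\cC_0$ is the union of two affine open subsets $U_1$ and $U_2$. Infinitesimal deformations of
smooth affine schemes are trivial. So $\cC$ is obtained by gluing the two schemes
$U_i\times\operatorname{Spec}R$ by an automorphism $\exp(v)$, where $v$ is a relative vector field on
$U_1\cap U_2$ with coefficients in $tR$.

Change the base to $J^\natural(\cC_0/B)$. Since the curve has a section, there is a universal pair
$(\cL,\nabla)$. On its relative de Rham complex over $U_1\cap U_2$, tensored with $R$, consider the Lie
derivative $\mathfrak L:=\nabla i_v+i_v\nabla$. Gluing by $\exp(\mathfrak L)$ gives the de Rham complex
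of a flat line bundle on $\cC$. We have
$$
\exp(\mathfrak L)-1\ =\ \nabla h+h\nabla,\qquad h\ :=\ \sum_{j\geq1}\frac{i_v\mathfrak L^{j-1}}{j!},
$$
and the sum is finite. This homotopy gives an algebraic isomorphism between the Mayer--Vietoris
complexes for the gluings by $\exp(\mathfrak L)$ and by the identity. On analytic horizontal sections
$\exp(\mathfrak L)$ is the identity and $h$ is zero. Hence the flat line bundle on $\cC$ has constant
monodromy, and the resulting isomorphism of its first de Rham cohomology with $H_\chi\otimes R$ is the
one used to define $F_\chi$.

Over the open subset where the line bundle is nontrivial, the first de Rham cohomology and its
submodule of global $1$-forms are locally free and commute with base change. So on that open subset the
$k$-jet of $F_\chi$ is an algebraic section of a bundle with fiber $\cJ_k$. Therefore $\cY$ defines a
closed subset of the open part of $X$ where all $m$ line bundles are nontrivial. Its union with the
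complement of this open part is the required $\Sigma_B$.
\end{proof}

\begin{proposition}\label{group}
There is an integer $N$, depending only on $g$ and $\cY$, with the following property. For every family
$\{C_t\}$, every $s\in S$ and every finite subgroup $G\subset J^m$ contained in $\Sigma$, there is an
abelian subvariety $A\subset J^m$ such that
\begin{enumerate}
\item $A^\natural\subset\Sigma$,
\item the index of $G\cap A$ in $G$ is at most $N$, and
\item each of the $m$ projections of $A$ to $J$ has degree at most $N$.
\end{enumerate}
\end{proposition}

\begin{proof}
Embed the scheme $X$ of Lemma \ref{algebraic} as a locally closed subscheme of $\mathbb P^r\times B$.
The closed subset $\{(x,y)\,\vert\,xy\in\Sigma_B\}$ of $X\times_BX$ is cut out by finitely many
bihomogeneous equations, which can be taken of a common degree $\delta$ in $y$. So in each fiber $X_b$
every translate of $\Sigma$ is cut out by forms of degree $\delta$. The same is then true for every
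intersection of translates. The subsets of the $X_b$ that are cut out by linear spaces of forms of
degree $\delta$ make up a family of finite type. Consequently there is a uniform bound $N$ for the
number of their irreducible components, and for the degrees of the closures of the images of these
components under the $m$ projections to $J$.

Set
$$
W\ :=\ \bigcap_{h\in G}h\Sigma,\qquad Q\ :=\ \bigcap_{w\in W}w^{-1}W\ =\ \{x\,\vert\,xW\subset W\}.
$$
If $xW\subset W$, then the descending chain of closed sets $x^iW$ is stationary, so $xW=W$. Thus $Q$ is
an algebraic subgroup, and it contains $G$. Since $G\subset\Sigma$, we have $1\in W$, and hence
$Q\subset W\subset\Sigma$. Also, $Q$ is an intersection of translates of $\Sigma$, so it has at most
$N$ components. Let $A\subset J^m$ be the image of its identity component. Then (2) and (3) hold by the
choice of $N$, and (1) follows from Lemma \ref{natural}.
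\end{proof}

\section{Totally geodesic subvarieties and the Prym locus}\label{se5}

It will be seen that a totally geodesic subvariety of bounded dimension forces the limit maps
$\Phi_{L,\omega}$ to be rational in $u$. We first show that this cannot happen.

\begin{proposition}\label{irrational}
Let $\{C_t\}$ be admissible, let $A\subset J$ be a nonzero abelian subvariety, and let $\omega\in V_A$
be general. Then there is a nontrivial $L\in A$ for which $\Phi_{L,\omega}$ is not a rational function
of $u$.
\end{proposition}

\begin{proof}
By Bertini's theorem, the divisor $Z$ of $\omega$ is the sum of the base divisor of $V_A$ and a reduced
divisor disjoint from it. Let $\mu_t$ and $\mu$ be as in \eqref{beltrami}, vanishing near $Z$. The
class $v:=[\overline\omega]$ lies in $\Lie A\subset H^1(C,\cO_C)$, and
\begin{equation}\label{positive}
v\cup\omega\ \neq\ 0\quad\text{ in }\ H^1(C,K_C).
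\end{equation}
Assume that $\Phi_{L,\omega}$ is rational for every nontrivial $L\in A$. It will be shown that $\xi=0$,
which contradicts admissibility.

\medskip
\noindent\emph{Step 1. The class $\xi\cup\omega\in H^1(C,\cO_C)$ is zero.}

Let $\cG\subset\bC\times J_Z$ be the Zariski closure of the subgroup $\{(u,\exp(u\,\xi\omega))\}$, and
let $\cG_0\subset J_Z$ be the kernel of its projection to $\bC$. The image $E$ of $\cG$ in $J$ is the
smallest abelian subvariety tangent to $\xi\cup\omega$. It is contained in $A$ by \eqref{tangent}. The
group $\cG_0$ also maps onto $E$, because the algebraic group $\cG/\cG_0=\bC$ has no nonzero
homomorphism to an abelian variety. Suppose that $E$ is nonzero. Choose a nontrivial $L\in A$, taking
it outside $E$ if $E\neq A$.

The rational map $\Phi_{L,\omega}$ extends to a morphism on $\bC$. The identity
$\Psi_L(x)=\Phi_{L,\omega}(u)$ holds for $(u,x)$ in a Zariski dense subset of $\cG$. So it holds on
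$\cG$ wherever $\Psi_L$ is defined. Taking $u=0$ gives
$$
x\,\cF_L\ =\ \cF_{L\otimes\overline x}\qquad\text{for all $x\in\cG_0$ with $L\otimes\overline x$
nontrivial.}
$$
In particular, the kernel of $\cG_0\la E$ preserves $\cF_L$. Hence the subspaces $x\cF_L$ form a
$\cG_0$-equivariant subbundle $\cF'$ of $\cH$ over the whole coset $LE$, and $\cF'$ agrees with $\cF$
away from $\cO_C$. The line bundle $\det\cF'$ is invariant under translations, so it is numerically
trivial.

On the other hand, the determinant of the cohomology of $K_C$ twisted by the Poincar\'e bundle has
class $-\Theta$ \cite[Ch.~VIII, \S2]{acgh}, and away from $\cO_C$ it is $\det\cF$. This is a
contradiction if $E\neq A$, since then $\cO_C\notin LE$. It is also a contradiction if $\dim E\geq2$,
since then a line bundle on $LE$ is determined by its restriction to the complement of a point.

There remains the case where $E=A$ is an elliptic curve, with tangent vector $v$. Let $R^0$ and $R^1$
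be the direct images on $E$ of $K_C$ twisted by the Poincar\'e bundle. Near the origin they are the
kernel and the cokernel of a map
$$
H^0(C,K_C)\otimes\cO_E\ \la\ H^1(C,K_C)\otimes\cO_E
$$
that vanishes at the origin and whose derivative there is the cup product with $v$. By
\eqref{positive}, the sheaf $R^1$ has length one, and the fiber of $R^0$ at the origin is a hyperplane
of $H^0(C,K_C)$ that does not contain $\omega$. This hyperplane restricts injectively to $Z$. So $R^0$
is a subbundle of $\cH\vert_E$, and therefore $R^0=\cF'$. It follows that
$0=\deg\cF'=1-\Theta\cdot E$. This is impossible, because $(J,\Theta)$ is indecomposable.

\medskip
By Step 1 we have $\mu\omega=\debar f$ for a $C^\infty$ function $f$, which is holomorphic near $Z$.

\medskip
\noindent\emph{Step 2. The function $f$ takes the same value at all the points of $Z$.}

The solutions of $\debar\beta=u\,\debar f\wedge\beta$ are the products of $e^{uf}$ with holomorphic
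forms. So
$$
\Phi_{L,\omega}(u)\ =\ e^{uf}\cF_L ,
$$
where $f$ acts on $\cH_L$ by multiplication. Let $f$ act on $\ext^n\cH_L$ as a derivation, and write a
generator of $\ext^n\cF_L$ as a sum $\sum_\lambda\sigma_\lambda$ of generalised eigenvectors. Then
$e^{uf}\sigma_\lambda$ is the product of $e^{\lambda u}$ with a polynomial. As $\Phi_{L,\omega}$ is
rational, only one $\sigma_\lambda$ is nonzero. Hence $\cF_L$ is preserved by the semisimple part of
$f$.

Suppose that $f$ takes at least two values on the points of $Z$. Write $Z=Z_1+Z_2$, where $Z_1$ is the
part of $Z$ supported where $f$ takes one chosen value. Then $\cF_L$ is the direct sum of its subspaces
of sections vanishing on $Z_2$ and on $Z_1$. In other words,
\begin{equation}\label{split}
h^0(L(Z_1))+h^0(L(Z_2))\ =\ g-1\qquad\text{for all nontrivial } L\in A .
\end{equation}
Let $L$ tend to $\cO_C$ along a disc in $A$ with tangent vector $v$. The limit of $H^0(C,L(Z_i))$ is a
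subspace of $H^0(C,\cO_C(Z_i))$ that is annihilated by the cup product with $v$. It does not contain
the section $1$. Indeed, the image of $v$ in $H^1(C,\cO_C(Z_i))$ is nonzero, because by
\eqref{positive} it pairs nontrivially with $\omega\in H^0(C,K_C(-Z_i))$. So \eqref{split} gives
$$
h^0(\cO_C(Z_1))+h^0(K_C(-Z_1))\ \geq\ g+1 .
$$
By the equality case of Clifford's theorem \cite[Ch.~III, \S1]{acgh}, the curve $C$ is hyperelliptic
and $Z_1$ is preserved by the hyperelliptic involution $\iota$. The chosen value was arbitrary, so
$f(\iota p)=f(p)$ for every point $p$ of $Z$.

Now $\iota$ fixes $\xi$ by Definition \ref{admissible}(d), and $\iota^*\omega=-\omega$. So $\iota$ acts
by $-1$ on $\xi\omega$. Up to sign, $\xi\omega$ is the image of $f\vert_Z$ under the coboundary map
$H^0(\cO_Z)\la H^1(C,\cO_C(-Z))$, whose kernel consists of the constants. Therefore $f+f\circ\iota$ is
constant on $Z$. Thus $f$ takes only one value on the points of $Z$, which is a contradiction.

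\medskip
\noindent\emph{Step 3. The class $\xi$ is zero.}

After subtracting a constant, $f$ vanishes at all the points of $Z$. We claim that it vanishes on the
scheme $Z$. This has to be checked only at a base point $p$ of $V_A$, say of multiplicity $k$.

Extend $\omega$ to a holomorphic family $\omega_t\in V_A(t)$, viewed by \eqref{beltrami} as a family of
closed forms on $C$. Let $\dot\omega$ be its derivative at $t=0$. The $(0,1)$-part of $\dot\omega$ is
$\mu\omega$, so $\dot\omega-df$ is a holomorphic $1$-form. Its class lies in $\Lambda_\bC$, where
$\Lambda$ is the Hodge substructure of $A$. Hence $\dot\omega-df\in V_A$, and this form vanishes at $p$
to order at least $k$.

Since $\mu_t$ vanishes near $p$, a holomorphic coordinate $z$ at $p$ is holomorphic on every $C_t$. By
Definition \ref{admissible}(c), near $p$ the form $\omega_t$ is divisible by $(z-z(p(t)))^k$ for a
holomorphic section $p(t)$ through $p$. So $\dot\omega$ vanishes at $p$ to order at least $k-1$. The
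same is then true of $df$, and the claim follows.

Consequently $f/\omega$ is a $C^\infty$ vector field on $C$. It satisfies $\debar(f/\omega)=\mu$, and
so $\xi=0$.
\end{proof}

\begin{theorem}\label{geodesic}
For all $g\geq 2$ and $D\geq0$ there is an integer $d_0(g,D)$ such that the following holds for
$d\geq d_0(g,D)$. If $\{C_t\}$ is a nonconstant family over a disc and $G\subset J$ has order $d$, then
the period map of the Prym varieties $P_t$ does not take values in a totally geodesic complex
submanifold of the Siegel space of dimension at most $D$.

Consequently, $\cP^{-1}(Y)$ is finite for every totally geodesic subvariety $Y\subset\cA$ with
$\dim Y\leq D$.
\end{theorem}

\begin{proof}
For $1\leq e\leq\binom{n+D}{n}$ set $S:=(\bC[t]/(t^{2e}))^e$. Define $\cY^e\subset S\times\cJ_{2e-1}$
as follows. A point $w=(w_0,\dots,w_{e-1})$ of $S$ and a jet with Pl\"ucker vector $\sigma$ give a
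point of $\cY^e$ if, for all linear forms $\phi$ and $\psi$ on $\ext^n\bC^{2n}$, the $2e$ elements
\begin{equation}\label{dependent}
w_i\,\phi(\sigma),\quad w_i\,\psi(\sigma)\qquad(0\leq i<e)
\end{equation}
of $\bC[t]/(t^{2e})$ are linearly dependent. This is the vanishing of their Wronskian at $0$, so it is
a closed and invariant condition. Choose $d_0(g,D)$ larger than all the integers that Proposition
\ref{group} attaches to the sets $\cY^e$.

Suppose that $d\geq d_0(g,D)$ and that the period map takes values in a totally geodesic complex
submanifold $\widetilde Y$ of dimension at most $D$. Use the Harish-Chandra realization of the Siegel
space centred at $P_0$. In it, a point is the graph of a linear map
$\theta:H^{1,0}(P_0)\la H^{0,1}(P_0)$. The rotations $\theta\longmapsto e^{is}\theta$ are isometries
that preserve the tangent space of $\widetilde Y$ at the origin. So they preserve $\widetilde Y$, which
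is therefore open in a linear subspace. Hence the entries of the matrix $\theta(t)$ of $P_t$ span a
space of functions of dimension at most $D$.

Let $W$ be the space of polynomials of degree at most $n$ in these entries. Its dimension $e$ is at
most $\binom{n+D}{n}$. By \eqref{eigen}, for each nontrivial $\chi\in G$ the space $F_\chi(t)$ is the
graph of an $n\times n$ block of $\theta(t)$. The minors of this block are the coordinates of a
Pl\"ucker vector $\sigma$, and they lie in $W$.

Using Lemma \ref{general}, move the origin to a point where the family is admissible and the Wronskian
of a basis of $W$ is nonzero. Then $W$ has a basis $w=(w_0,\dots,w_{e-1})$ with $w_i=t^i+O(t^e)$. For
any $\phi$ and $\psi$, the functions $\phi(\sigma)$ and $\psi(\sigma)$ are linear combinations of the
$w_i$. So the identity $\psi(\sigma)\phi(\sigma)-\phi(\sigma)\psi(\sigma)=0$ shows that the functions
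\eqref{dependent} are linearly dependent. Thus $F_\chi$ satisfies $\cY^e_w$ for every nontrivial
$\chi\in G$. By Proposition \ref{group} and the choice of $d_0(g,D)$, there is a nonzero abelian
subvariety $A\subset J$ such that $F_\chi$ satisfies $\cY^e_w$ for all $\chi=(L,\nabla)\in A^\natural$
with $L$ nontrivial.

Take a nontrivial $L\in A$, a lift $(L,\nabla)\in A^\natural$, and a nonzero $\omega\in V_A$. Then
$(L,\nabla+\omega/\hbar)\in A^\natural$ for all $\hbar\neq0$. Substitute $t=\hbar u$ in
\eqref{dependent}, and note that $\hbar^{-i}w_i(\hbar u)$ tends to $u^i$ as $\hbar\to0$. By Theorem
\ref{limit}, if $\sigma$ now denotes a Pl\"ucker vector of $\Phi_{L,\omega}$, then the Wronskian of
\begin{equation}\label{dependent2}
u^i\phi(\sigma),\quad u^i\psi(\sigma)\qquad(0\leq i<e)
\end{equation}
vanishes at $u=0$. This is true for every nontrivial $L\in A$. The space of polynomials of degree less
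than $e$ is invariant under translation, so by \eqref{tangent} and \eqref{shift} the Wronskian vanishes
at every small $u$. Hence the functions \eqref{dependent2} are linearly dependent. So all the ratios of
the Pl\"ucker coordinates of $\Phi_{L,\omega}$ are rational functions of $u$. This contradicts
Proposition \ref{irrational}, and the first assertion is proved.

If $\cP^{-1}(Y)$ is infinite, then it contains an algebraic curve, and so there is a nonconstant family
over a disc with $[P_t]\in Y$. The inverse image of $Y$ in the Siegel space is a countable union of
totally geodesic submanifolds of dimension at most $D$. The period map takes values in one of them,
contrary to the first assertion.
\end{proof}

\begin{corollary}\label{co}
Let $d\geq d_0(g,3g-3)$. No totally geodesic subvariety of positive dimension is generically contained
in $\cP(\cR_{g,d})$. Moreover, $P(C,G)$ has complex multiplication for only finitely many points of
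$\cR_{g,d}$.
\end{corollary}

\begin{proof}
The Prym locus has dimension at most $3g-3$, which gives the first assertion. The fibers of $\cP$ are
finite, because points are totally geodesic. So if the second assertion fails, the Zariski closure of
the set of CM points of the Prym locus has a component $Y$ of positive dimension. By the Andr\'e--Oort
conjecture, proved for the moduli of abelian varieties by Tsimerman \cite{tsimerman}, the components of
the Zariski closure of a set of CM points are special. So $Y$ is totally geodesic. It has dimension at
most $3g-3$ and $\cP^{-1}(Y)$ is infinite, which contradicts Theorem \ref{geodesic}.
\end{proof}

\begin{corollary}
Fix $g\geq 2$ and $k\geq1$. For all large primes $\ell$, there are at most countably many points of
$\cR_{g,\ell}$ for which every simple factor of $P(C,G)$ has dimension at most $k$.
\end{corollary}

\begin{proof}
The space $H^1(P(C,G),\bQ)$ has dimension $2g-2$ over $\bQ(\zeta_\ell)$, and this field preserves each
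isotypic component. So there are at most $2g-2$ pairwise nonisogenous simple factors. Hence $P(C,G)$
lies in one of countably many special subvarieties of dimension at most $(g-1)k(k+1)$, and Theorem
\ref{geodesic} applies.
\end{proof}

\section{Monodromy of Prym varieties along a curve}\label{se6}

In this section $g\geq3$. An abelian subvariety $A\subset J$ will be called \emph{regular} if the
linear system $|V_A|$ has no base points and maps $C$ birationally onto its image. For example, $J$ is
regular exactly when $C$ is not hyperelliptic.

A small monodromy group produces linear relations among Pl\"ucker coordinates. The next proposition
says when such relations can hold in the limit.

\begin{proposition}\label{independent}
Let $\{C_t\}$ be admissible and let $m\in\{1,2\}$. Let $A\subset J^m$ be an abelian subvariety whose
projections to $J$ are regular, and take $(L_j)\in A$ with all the $L_j$ nontrivial. For
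$(\omega_j)\in V_A$ with all the $\omega_j$ nonzero, let $\sigma_j$ be a Pl\"ucker vector of
$\Phi_{L_j,\omega_j}$. Assume that the coordinates of $\bigotimes_j\sigma_j(u)$ are linearly dependent
functions of $u$ for every such $(\omega_j)$. Then $m=2$, and $\tau^*L_2=L_1^{\pm1}$ for some
automorphism $\tau$ of $C$.
\end{proposition}

\begin{proof}
Let $k\subset\bC$ be a countable algebraically closed field over which $C$, $\xi$, $V_A$ and the $L_j$
are defined. Choose $(\omega_j)\in V_A$ generic over $k$. Let $K$ be the field generated over $k$ by
its coordinates, and set $\Gamma:=\operatorname{Aut}(\bC/K)$. By regularity, the divisor $Z_j$ of
$\omega_j$ is reduced and none of its points is defined over $k$. The field $K$ is purely
transcendental over $k(\omega_j)$. So, by the monodromy theorem for hyperplane sections of a curve
\cite[Ch.~III, \S1]{acgh}, the group $\Gamma$ acts on $Z_j$ as the full symmetric group.

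\medskip
\noindent\emph{Step 1. The group $J_{Z_j}$ contains no nonzero abelian variety.}

Let $E\subset J$ be the image of an abelian variety contained in $J_{Z_j}$. The two are isogenous. Like
every abelian subvariety of $J$, the variety $E$ is defined over $k$. For $p,q\in Z_j$, push out the
extension $J_{Z_j}$ by the character $x\longmapsto x_p/x_q$ of the torus $(\bC^*)^{Z_j}/\bC^*$. The
result is the extension of $J$ by $\bC^*$ that corresponds, up to sign, to $\cO_C(p-q)\in J=J^\vee$. It
splits over an abelian variety isogenous to $E$, so the image of $\cO_C(p-q)$ in $E^\vee$ is torsion.
Sum over $q\in Z_j$. It follows that the morphism
$$
C\ \la\ E^\vee,\qquad x\ \longmapsto\ \cO_C((2g-2)x)\otimes K_C^{-1},
$$
which is defined over $k$, sends $p$ to a point defined over $k$. As $p$ is not defined over $k$, the
morphism is constant. But the differences of its values generate $E^\vee$. So $E$ is zero.

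\medskip
\noindent\emph{Step 2. We have $m=2$, and there is a $\Gamma$-equivariant bijection $Z_1\la Z_2$.}

Let $\cG\subset\prod_jJ_{Z_j}$ be the smallest algebraic subgroup whose Lie algebra contains
$(\xi\omega_j)$. It is the Zariski closure of the corresponding one-parameter subgroup, and it is
preserved by $\Gamma$. Let $T$ be the identity component of its intersection with the torus
$\prod_j(\bC^*)^{Z_j}/\bC^*$. Then $\cG/T$ is an abelian variety. So by Step 1,
\begin{equation}\label{trivial}
\text{every homomorphism $\cG\la J_{Z_j}$ that is trivial on $T$ is trivial.}
\end{equation}
The rational characters of $(\bC^*)^{Z_j}/\bC^*$ form the space $U_j\subset\bQ^{Z_j}$ of vectors with
sum zero. This is an absolutely irreducible representation of $\Gamma$. Let $R\subset\bigoplus_jU_j$ be
the subrepresentation spanned by the characters that are trivial on $T$. Since $\xi\omega_j\neq0$, the
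projection of $\cG$ to $J_{Z_j}$ is nontrivial. By \eqref{trivial}, $R$ does not contain $U_j$, and
hence
\begin{equation}\label{meet}
R\cap U_j\ =\ 0 .
\end{equation}

The Pl\"ucker coordinates of $\cF_{L_j}\subset\cH_{L_j}$ are indexed by the subsets of $Z_j$ with $n$
elements. One of them is nonzero and $\Gamma$ permutes these subsets transitively, so all of them are
nonzero. By assumption, a nonzero linear form vanishes on $\bigotimes_j\sigma_j(u)$ for all small $u$.
By Zariski density it vanishes on $\bigotimes_j\ext^n\Psi_{L_j}(x_j)$ for all $(x_j)\in\cG$ at which
this line is defined, and in particular for all $(x_j)\in T$. On $T$ the coordinates of this line are,
up to a common factor and a common inversion of the variables, nonzero multiples of the monomials
$$
\prod_j\ \prod_{p\in I_j}x_{j,p},\qquad I_j\subset Z_j,\quad |I_j|=n .
$$
Distinct characters of $T$ are linearly independent. So the ratio of two of these monomials is trivial
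on $T$. Thus $R$ contains a nonzero vector whose entries lie in $\{0,1,-1\}$.

In view of \eqref{meet}, we get that $m=2$ and that $R$ is the graph of an isomorphism of
representations $U_1\la U_2$. Hence each element of $\Gamma$ has as many fixed points in $Z_1$ as in
$Z_2$. So the two actions have the same kernel, and the induced isomorphism of symmetric groups sends
transpositions to transpositions. Such an isomorphism comes from a bijection $b:Z_1\la Z_2$, which is
then $\Gamma$-equivariant. By Schur's lemma $R$ is the graph of a scalar multiple of $b$. The vector
found above shows that the scalar is $\pm1$. So there is $\epsilon\in\{1,-1\}$ with
\begin{equation}\label{sign}
b^*x_2\ =\ x_1^{\epsilon}\qquad\text{for all }(x_1,x_2)\in T .
\end{equation}

\medskip
\noindent\emph{Step 3. Construction of $\tau$.}

Take $p\in Z_1$. The points $p$ and $b(p)$ have the same stabilizer, so $K(p)=K(b(p))$. These are the
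function fields over $k$ of the two incidence varieties
$$
\mathcal I_j\ :=\ \{(x,\alpha_1,\alpha_2)\in C\times V_A\ \vert\ \alpha_j(x)=0\},\qquad j=1,2,
$$
which are vector bundles over $C$. We obtain a birational map from $\mathcal I_1$ to $\mathcal I_2$
over $V_A$. A rational map from a vector space to $C$ is constant, so this map and its inverse send
fibers to fibers. Hence it induces an automorphism $\tau$ of $C$, defined over $k$, with
$\tau(p)=b(p)$. By equivariance, $\tau$ agrees with $b$ on $Z_1$.

For general $x\in C$, the linear forms $\alpha_1(x)$ and $\alpha_2(\tau x)$ on $V_A$ have the same
kernel. So there is a rational function $c$ on $C$ such that
$$
\tau^*\alpha_2\ =\ c\,\alpha_1\qquad\text{for all }(\alpha_1,\alpha_2)\in V_A .
$$
The forms $\alpha_1$ have no common zero, so $c$ has no pole and is constant. By \eqref{sign} and
\eqref{trivial}, the homomorphism
$$
\cG\ \la\ J_{Z_1},\qquad (x_1,x_2)\ \longmapsto\ \tau^*x_2\cdot x_1^{-\epsilon},
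$$
is trivial. As $\tau$ fixes $\xi$, its derivative sends $(\xi\omega_1,\xi\omega_2)$ to
$(c-\epsilon)\,\xi\omega_1$. Therefore $c=\epsilon$. By complex conjugation, the derivative of
$(M_1,M_2)\longmapsto\tau^*M_2\otimes M_1^{-\epsilon}$ vanishes on $\Lie A$. So this homomorphism is
trivial on $A$, and $\tau^*L_2=L_1^\epsilon$.
\end{proof}

\begin{lemma}\label{wedge}
Let $H$ be a vector space of dimension $2n\geq4$, and let $M\subset\SL(H)$ be a connected semisimple
group that acts irreducibly on $\ext^nH$. Then $M=\SL(H)$.
\end{lemma}

\begin{proof}
By Pieri's rule, $\End(\ext^jH)$ is a $\GL(H)$-submodule of $\End(\ext^nH)$ for every $j$. So $M$ acts
irreducibly on every $\ext^jH$. Therefore a Borel subgroup of $M$ preserves exactly one subspace
$H_j\subset H$ of each dimension $j$. Its unipotent radical acts nontrivially on each
$H_{j+1}/H_{j-1}$. Otherwise this quotient would be a sum of two characters, and there would be a
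second invariant subspace of dimension $j$. Hence a general element of the unipotent radical has a
single Jordan block.

A connected semisimple subgroup of $\SL(2n,\bC)$ containing a unipotent element with a single Jordan
block is $\SL(2n,\bC)$, or $\operatorname{Sp}(2n,\bC)$, or the image of an irreducible representation
of $\SL(2,\bC)$ \cite[Theorem 11.6]{katz}. In the last two cases an alternating form is preserved, and
so $\ext^2H$ is reducible.
\end{proof}

\begin{definition}\label{exceptional}
A pair $(C,G)$ is \emph{$N$-exceptional} if either $G$ lies in an abelian subvariety of degree at most
$N$ that is not regular, or $G$ is preserved by a nontrivial automorphism of $C$.
\end{definition}

\begin{theorem}\label{monodromy}
For every $g\geq3$ there is an integer $N\geq 2$ with the following property. Let $\ell>N$ be a prime,
and consider a nonisotrivial family of connected \'etale $\bZ/\ell\bZ$-covers of curves of genus $g$
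over a smooth irreducible algebraic curve. Assume that uncountably many fibers are not $N$-exceptional.
Then the connected algebraic monodromy group of the family of Prym varieties is
$$
M\ =\ \prod_{a=1}^{(\ell-1)/2}\SL(H_{\chi^a}),
$$
where $\chi$ is a generator of $G$.
\end{theorem}

\begin{proof}
For $m\in\{1,2\}$ set $e:=\binom{2n}{n}^m$. Let $\cY^{(m)}\subset\cJ_{e-1}^{\,m}$ be defined by the
vanishing at $0$ of the Wronskian of the $e$ coordinates of the tensor product of the Pl\"ucker
vectors. Let $N\geq 2$ be an integer that serves in Proposition \ref{group} for both of these sets.

The group $M$ is defined over $\bQ$ and is semisimple \cite[Corollaire 4.2.9]{hodge2}. The polarization
makes $H_{\chi^{-1}}$ dual to $H_\chi$, so $M$ lies in the stated product. After a finite \'etale base
change we may assume that the algebraic monodromy group is connected. By Lemma \ref{general} there is a
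small disc in the base over which the family is admissible and whose central fiber $(C,G)$ is not
$N$-exceptional.

We claim that, for every generator $\chi$ of $G$ and every $a\not\equiv0,\pm1$ modulo $\ell$, the group
$M$ acts irreducibly on both
\begin{equation}\label{reps}
\ext^nH_\chi\qquad\text{and}\qquad\ext^nH_\chi\otimes\ext^nH_{\chi^a}.
\end{equation}
In the first case set $m:=1$ and $G':=G$. In the second case set $m:=2$ and let $G'\subset J^2$ be
generated by $(\chi,\chi^a)$. Suppose that the representation is reducible. Its Galois conjugates are
the representations $\bigotimes_j\ext^nH_{\chi_j}$ with $(\chi_j)\in G'\setminus\{1\}$, so all of these
are reducible.

By a theorem of Deligne \cite[Proposition 1.13]{finitude}, a polarizable complex variation of Hodge
structure on a smooth algebraic variety is a direct sum of variations whose local systems are
irreducible. The smallest nonzero step of the Hodge filtration of $\bigotimes_j\ext^nH_{\chi_j}$ is the
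line $\bigotimes_j\ext^nF_{\chi_j}(t)$. This line therefore lies in one of the summands, which is a
proper flat subspace. So $(F_{\chi_j})$ satisfies $\cY^{(m)}$ for every nontrivial element of $G'$.

Let $A\subset J^m$ be given by Proposition \ref{group}. As $G'$ has prime order $\ell>N$, it is
contained in $A$. The projections of $A$ contain $G$ and have degree at most $N$, so they are regular.
Take $(L_j)\in A$ with nontrivial components, a lift $((L_j,\nabla_j))\in A^\natural$, and
$(\omega_j)\in V_A$ with nonzero components. Apply Theorem \ref{limit} to each component of
$((L_j,\nabla_j+\omega_j/\hbar))\in A^\natural$. It follows that $(\Phi_{L_j,\omega_j})$ satisfies
$\cY^{(m)}$. By \eqref{tangent} and \eqref{shift}, the Wronskian vanishes for all small $u$, so the
coordinates in question are linearly dependent.

Now apply Proposition \ref{independent}, taking for $(L_j)$ the given generator of $G'$. It shows that
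$m=2$ and that $\tau^*\chi^a=\chi^{\pm1}$ for an automorphism $\tau$ of $C$. This automorphism
preserves $G$, and it is nontrivial because $a\not\equiv\pm1$. So $(C,G)$ is $N$-exceptional. This
contradiction proves the claim.

By the claim and Lemma \ref{wedge}, $M$ maps onto each factor $\SL(H_{\chi^a})$. Suppose that it does
not map onto the product of two of the factors. By Goursat's lemma, the image of its Lie algebra is
then the graph of an automorphism of $\mathfrak{sl}(2n,\bC)$. The representation $\ext^n\bC^{2n}$ is
self-dual and is preserved by all automorphisms. So the corresponding tensor product in \eqref{reps} is
reducible, contrary to the claim. Finally, a subalgebra of a product of simple Lie algebras that maps
onto every pair of factors is the whole product \cite[pp.~790--791]{ribet}.
\end{proof}

With $N$ as in Theorem \ref{monodromy}, let $\cE_g\subset\cM_g$ be the locus of curves that have a
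nontrivial automorphism, or whose Jacobian has a nonzero proper abelian subvariety of degree at most
$N$. Abelian subvarieties of bounded degree are parametrized by a scheme that is proper over the base,
so $\cE_g$ is Zariski closed. It is a proper subset, since a very general curve of genus $g\geq3$ has a
simple Jacobian and no nontrivial automorphism.

\begin{corollary}\label{hodge}
Let $\ell>N$ be a prime. Along every irreducible algebraic curve in $\cR_{g,\ell}$ that does not lie
over $\cE_g$, the connected monodromy group is \eqref{max}. Moreover, there are at most countably many
points of $\cR_{g,\ell}$ with $[C]\notin\cE_g$ at which the complexified Hodge group of $P(C,G)$ is
smaller than \eqref{max}.
\end{corollary}

\begin{proof}
If $[C]\notin\cE_g$, then $C$ is not hyperelliptic, so $J$ is regular and no pair $(C,G)$ is
$N$-exceptional. A curve in $\cR_{g,\ell}$ carries a family of covers after a generically finite base
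change, and the connected monodromy group does not depend on this choice. The family is nonisotrivial
because $\cR_{g,\ell}$ is finite over $\cM_g$. So the first assertion follows from Theorem
\ref{monodromy}.

The locus where the Hodge group is smaller than \eqref{max} is a countable union of inverse images of
special subvarieties, and these are algebraic. If it has uncountably many points with $[C]\notin\cE_g$,
then it contains an algebraic curve that does not lie over $\cE_g$. At a very general point of this
curve the Hodge group contains the connected monodromy group \cite{andre}, which is \eqref{max}. This
is a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{andre} Y. Andr\'e, Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed
part, \emph{Compositio Math.} \textbf{82} (1992), 1--24.

\bibitem{acgh} E. Arbarello, M. Cornalba, P. A. Griffiths and J. Harris, \emph{Geometry of algebraic
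curves, Vol.~I}, Springer, 1985.

\bibitem{bku} G. Baldi, B. Klingler and E. Ullmo, On the distribution of the Hodge locus,
\emph{Invent. Math.} \textbf{235} (2024), 441--487.

\bibitem{bu} G. Baldi and D. Urbanik, Effective atypical intersections and applications to orbit
closures, arXiv:2406.16628.

\bibitem{bd} G. Binyamini and C. Daw, Effective computations for weakly optimal subvarieties,
arXiv:2105.12760.

\bibitem{bcfg} I. Biswas, E. Colombo, P. Frediani and A. Ghigi, A twisted bidifferential, second
fundamental form of Prym map and projective structures, arXiv:2610.28156.

\bibitem{chen} J. Chen, On the Coleman--Oort conjecture, arXiv:2612.29287.

\bibitem{tchen} T. Chen, The associated map of the nonabelian Gauss--Manin connection,
\emph{Cent. Eur. J. Math.} \textbf{10} (2012), 1407--1421.

\bibitem{cf1} E. Colombo and P. Frediani, Prym map and second Gaussian map for Prym-canonical line
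bundles, \emph{Adv. Math.} \textbf{239} (2013), 47--71.

\bibitem{cf2} E. Colombo and P. Frediani, A bound on the dimension of a totally geodesic submanifold in
the Prym locus, arXiv:1711.03421.

\bibitem{cfgp} E. Colombo, P. Frediani, A. Ghigi and M. Penegini, Shimura curves in the Prym locus,
arXiv:1706.02364.

\bibitem{hodge2} P. Deligne, Th\'eorie de Hodge, II, \emph{Publ. Math. IH\'ES} \textbf{40} (1971),
5--57.

\bibitem{finitude} P. Deligne, Un th\'eor\`eme de finitude pour la monodromie, in \emph{Discrete groups
in geometry and analysis}, Progr. Math. \textbf{67}, Birkh\"auser, 1987, 1--19.

\bibitem{fr} P. Frediani, Abelian covers and second fundamental form, arXiv:2105.07947.

\bibitem{gm} G. P. Grosselli and A. Mohajer, Shimura subvarieties in the Prym locus of ramified Galois
coverings, arXiv:2106.05704.

\bibitem{jklm} A. Javanpeykar, T. Kr\"amer, C. Lehn and M. Maculan, The monodromy of families of
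subvarieties on abelian varieties, arXiv:2210.05166.

\bibitem{katz} N. M. Katz, \emph{Gauss sums, Kloosterman sums, and monodromy groups}, Ann. of Math.
Stud. \textbf{116}, Princeton University Press, 1988.

\bibitem{kramer} T. Kr\"amer, Characteristic cycles and the microlocal geometry of the Gauss map, I,
\emph{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{55} (2022), 1475--1527.

\bibitem{lls} A. Landesman, D. Litt and W. Sawin, Big monodromy for higher Prym representations,
arXiv:2401.13906.

\bibitem{lo} H. Lange and A. Ortega, The Prym map of degree-7 cyclic coverings, \emph{Algebra Number
Theory} \textbf{10} (2016), 771--801.

\bibitem{lp} M. J. Larsen and R. Pink, Finite subgroups of algebraic groups, \emph{J. Amer. Math. Soc.}
\textbf{24} (2011), 1105--1158.

\bibitem{ls} B. Lawrence and W. Sawin, The Shafarevich conjecture for hypersurfaces in abelian
varieties, arXiv:2004.09046.

\bibitem{looijenga} E. Looijenga, Prym representations of mapping class groups, \emph{Geom. Dedicata}
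\textbf{64} (1997), 69--83.

\bibitem{mm} B. Mazur and W. Messing, \emph{Universal extensions and one dimensional crystalline
cohomology}, Lecture Notes in Math. \textbf{370}, Springer, 1974.

\bibitem{moh} A. Mohajer, Families of Prym varieties of abelian coverings and Shimura varieties,
arXiv:2202.04788.

\bibitem{mo} B. Moonen and F. Oort, The Torelli locus and special subvarieties, in \emph{Handbook of
moduli, Vol.~II}, International Press, 2013, 549--594.

\bibitem{ribet} K. A. Ribet, Galois action on division points of abelian varieties with real
multiplications, \emph{Amer. J. Math.} \textbf{98} (1976), 751--804.

\bibitem{serre} J.-P. Serre, \emph{Algebraic groups and class fields}, Grad. Texts in Math.
\textbf{117}, Springer, 1988.

\bibitem{simpson} C. Simpson, The Hodge filtration on nonabelian cohomology, in \emph{Algebraic
geometry, Santa Cruz 1995}, Proc. Sympos. Pure Math. \textbf{62}, Part 2, Amer. Math. Soc., 1997,
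217--281.

\bibitem{tsimerman} J. Tsimerman, The Andr\'e--Oort conjecture for $\cA_g$, \emph{Ann. of Math.}
\textbf{187} (2018), 379--390.

\end{thebibliography}

\end{document}
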